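# Weakly o-minimal Hrushovski constructions: failure of the trichotomy, and definable choice without o-minimality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that both halves of the Peterzil–Starchenko trichotomy fail for weakly o-minimal theories with exchange. One example has exactly the pregeometry of Hrushovski's ab initio construction and type-defines no infinite group. A second is a non-linear, non-valuational expansion of an archimedean ordered group that type-defines no infinite field. The same construction gives a non-valuational real closed field that has definable choice and is not o-minimal. This refutes a conjecture of Eleftheriou, Hasson and Keren.

## 1. Introduction

A theory of ordered structures is *weakly o-minimal* if, in every model, every definable subset of the line is a finite union of convex sets. A weakly o-minimal expansion of an ordered group is *non-valuational* if it has no definable proper non-zero convex subgroup [MMS].

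Non-valuational structures are very close to o-minimal ones. They have strong cell decomposition and a canonical o-minimal completion [We]. Bar-Yehuda, Hasson and Peterzil [BHP] showed that such a structure and its completion behave like a dense o-minimal pair. They also gave a linear example that does not come from such a pair. We ask whether two central theorems of o-minimality extend to this setting.

**The trichotomy.** Suppose that acl satisfies exchange, and write $\perp$ for acl-independence. The theory is *trivial* if $\operatorname{acl}(A)=\bigcup_{a\in A}\operatorname{acl}(a)$ for all non-empty $A$. It is *linear*, or weakly one-based [BV], if for every tuple $a$ and set $B$ there is $a'\equiv_B a$ with $a'\perp_B a$ and $a\perp_{a'}B$. For o-minimal theories, the Peterzil–Starchenko theorem [PS] gives:

- **(T1)** A non-trivial theory type-defines an infinite group.
- **(T2)** A non-linear theory defines an infinite field.

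For weakly o-minimal theories, Castle and Hasson [CH] proved (T1) assuming topological 1-basedness, which is linearity when exchange holds. Walsberg [Wa] found weakly o-minimal structures that interpret no infinite group, or no infinite field, although a field appears in a Shelah expansion. His examples are trivial and linear, respectively, so they are consistent with (T1) and (T2).

**Definable choice.** O-minimal expansions of ordered groups have definable choice after naming a non-zero constant. Eleftheriou, Hasson and Keren [EHK] showed that no non-o-minimal non-valuational structure then known has definable Skolem functions (see also [LS]). They conjectured that no such structure does.

We prove the following.

**Theorem A.** *There is a countable densely ordered structure $\mathcal M$, with weakly o-minimal theory and exchange, such that $(M,\operatorname{acl})$ is isomorphic to the pregeometry of Hrushovski's ab initio structure. Its theory is non-trivial and non-linear, and type-defines no infinite group, even in imaginary sorts.*

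**Theorem B.** *There is a non-valuational expansion of an archimedean ordered group whose theory is weakly o-minimal, has exchange and is non-linear, but type-defines no infinite field, even in imaginary sorts.*

**Theorem C.** *There is a non-valuational expansion of a real closed field whose theory is weakly o-minimal but not o-minimal, has definable Skolem functions, and eliminates imaginaries. In particular, it has definable choice.*

Thus (T1), (T2) and the conjecture of [EHK] all fail, and the linearity hypothesis in [CH] cannot be dropped. I know of no earlier counterexample to any of these statements. By Evans and Ferreira [EF], the geometry in Theorem A is also that of the countable saturated model of Hrushovski's strongly minimal set, under mild conditions on its multiplicity function.

**Method.** We take generic analytic functions $f_k$ and a countable dense set $M$ of reals. The set $M$ is closed under solving equations in the $f_k$, while the derivatives of the $f_k$ at points of $M$ are algebraically independent over $M$. Transversality gives quantifier elimination for the structure induced on $M$, and shows that its dimension is computed by a Hrushovski predimension. The tangencies from which [PS] builds a group and a field occur outside $M$.

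The predimension calculus is Hrushovski's [Hr]. Its connection with generic functions goes back to Zilber [Zi] and Wilkie [Wi1]. Related uses of generic functions in o-minimality appear in [Wi2, Gr, LG]. Johnson [Jo] recently built, by a different method, a weakly o-minimal field closed under a function but not under its derivative; see also [AHHJP].

## 2. A generic o-minimal structure

Let $\mathcal E$ be the separable Fréchet space of entire functions on $\mathbb C^2$ that are real on $\mathbb R^2$. Given $(g_k)\in\mathcal E^{\mathbb N}$, put $f_k=e^{g_k}$. Let $\mathbb R_f$ be the ordered real field expanded by the restrictions of all $\partial^\alpha f_k$ to all squares $[-m,m]^2$, $m\in\mathbb N$.

Throughout, $R\succeq\mathbb R_f$. The symbols dcl and dim refer to $R$, and td is transcendence degree. An element of $R$ is *bounded* if it lies in some $[-m,m]$. The functions $\partial^\alpha f_k$ make sense at pairs of bounded elements.

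We use two known facts.

- The structure $\mathbb R_f$ is o-minimal and polynomially bounded, being a reduct of $\mathbb R_{\rm an}$ [vdD]. By Miller's uniform bounds [Mi1, Mi2], every definable unary function in $R$ is eventually bounded by some $x^n$ with $n\in\mathbb N$. Also, a definable $C^\infty$ function in $R$ with zero Taylor series at a point vanishes near that point.
- An expansion of the ordered real field by a family of restricted analytic functions closed under differentiation is model complete [Ga]. So $\mathbb R_f$ is model complete.

Let $K\subseteq R$ be a subfield and $w\in R^n$. *Local equations for $w$ over $K$* are $n-\operatorname{td}(w/K)$ polynomials over $K$ that vanish at $w$ and have independent differentials there. They exist because $w$ is a smooth point of its Zariski locus over $K$. Near $w$, their zero set equals that locus.

A *jet map* is a map
$$J(x)=\Big(x,\ \big(\partial^\alpha f_k(x_i,x_j)\big)_{(k,\alpha,i,j)\in\Lambda}\Big)$$
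with $\Lambda$ finite. It is *defined at* $a$ if the arguments $a_i,a_j$ that occur are bounded. A *jet polynomial* is a function $p\circ J$, where $p$ is a polynomial over $\mathbb Q$.

**Lemma 2.1.** *Every $\emptyset$-definable set is a finite union of coordinate projections of closed $\emptyset$-definable sets, each of which is the zero set of a jet polynomial.*

*Proof.* Take an existential definition, introduce variables for its subterms, and pass to disjunctive normal form. Split into cases according to whether the arguments of each restricted function lie in its square. Replace $u\ge0$ by $u=v^2$ and $u>0$ by $uv^2=1$, with new variables $v$. Finally, take a sum of squares in each disjunct. The resulting equation confines all arguments of the $f_k$ to a fixed square, so its zero set is closed and definable. ∎

The next lemma is a standard desingularization argument; compare [JW] and [Jo, §3].

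**Lemma 2.2.** *Every tuple $\gamma$ from $\operatorname{dcl}(a)$ extends to a tuple $z\in R^l$ for which there are jet polynomials $F=(F_1,\dots,F_l)$ with $F(a,z)=0$ and $\det(\partial F/\partial z)(a,z)\ne0$.*

*Proof.* By Lemma 2.1 there is a non-empty closed definable set $Z=\{z:F_0(a,z)=0\}\subseteq R^l$, with $F_0$ a jet polynomial, all of whose points begin with $\gamma$. Choose $z\in Z$ by successively minimizing $\|z\|^2,z_1,\dots,z_l$.

Let $\mathcal A$ be the ring of germs at $z$ of functions $G(a,\cdot)$, where $G$ is a jet polynomial defined at $(a,z)$. This ring is closed under differentiation. Choose $F_1,\dots,F_r\in\mathcal A$ vanishing at $z$ with independent differentials, with $r$ maximal. Let $V$ be their zero manifold near $z$. Cramer's rule gives vector fields $\xi_i$, with coefficients in $\mathcal A$, that form a frame of $V$ near $z$.

If $G\in\mathcal A$ vanishes at $z$, maximality gives $(\xi_iG)(z)=0$ for all $i$. By iteration, $G|_V$ has zero Taylor series at $z$, and so vanishes near $z$. In particular, $V\subseteq Z$ near $z$.

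If $G\in\mathcal A$ has a local minimum on $V$ at $z$, then all $\xi_iG$ vanish at $z$, hence on $V$ near $z$. So $G|_V$ is constant near $z$. Apply this successively to $\|z\|^2,z_1,\dots,z_l$. It follows that $\dim V=0$, so $r=l$. ∎

**Lemma 2.3.** *We can choose $(g_k)$ dense in $\mathcal E$ so that the following holds in every $R$.*

**(G)** *Let $a$ have distinct coordinates and let $J$ be defined at $a$. If polynomials $p_1,\dots,p_r$ over $\mathbb Q$ vanish at $J(a)$ and have independent differentials there, then the $p_i\circ J$ have independent differentials at $a$.*

*Proof.* Since (G) is a first-order scheme, we work in $\mathbb R$. Fix $\Lambda$, $p=(p_1,\dots,p_r)$, an integer $m\ge1$ and a compact set $C$ of tuples with distinct coordinates. Require the conclusion of (G) at those $a\in C$ where $p(J(a))=0$ and the Gram determinant of the $dp_i$ at $J(a)$ is at least $1/m$. This is an open condition on $(g_k)$.

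It is also dense. Add a variable polynomial of degree at most $D$ to each $g_k$ that occurs. For large $D$, Hermite interpolation shows that
$$(a,\text{coefficients})\longmapsto J(a)$$
is a submersion wherever $a$ has distinct coordinates. By parametric transversality, almost every choice of coefficients makes $J$ transverse there to the manifold of regular zeros of $p$.

Countably many such conditions imply (G). The dense sequences also form a comeagre subset of $\mathcal E^{\mathbb N}$. Apply Baire's theorem. ∎

Fix such a sequence. Applying (G) to local equations for $J(a)$ over $\mathbb Q$ places $a$ on a $\emptyset$-definable manifold of dimension $\operatorname{td}J(a)-|\Lambda|$. Hence, for $a$ with distinct coordinates,
$$\dim a\le \operatorname{td}J(a)-|\Lambda|.\tag{1}$$

## 3. The construction

We treat three cases together.

| Case | $\Omega$ | $\rho(A)$ | Basic equations |
|---|---|---|---|
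| set | $R$ | cardinality of $A$ | $x_i=x_j$ |
| group | $R_{>0}$ | rank of the multiplicative group $\langle A\rangle$ | $x^\mu=x^\nu$ (monomials) |
| field | $R$ | $\operatorname{td}A$ | polynomial equations over $\mathbb Q$ |

In each case $\rho\ge\operatorname{td}$, and $\rho$ is the rank function of a pregeometry on $\Omega$. We call its closure operator *span*.

For tuples $b,c$ in $\Omega$ there are *local basic equations for $c$ over $b$*. These are $|c|-\rho(c/b)$ basic equations in $(x,y)$, satisfied by $(b,c)$, with two properties:

- their $y$-differentials at $(b,c)$ are independent;
- each solution $(b,c')$ with $c'$ near $c$ satisfies every basic equation that $(b,c)$ satisfies.

This is clear in the set case. In the group case, use a basis of the lattice $\{\nu:c^\nu\in\langle b\rangle\}$. In the field case, use local equations over $\mathbb Q(b)$.

A *special set* is a subset of $\Omega^n$ defined by finitely many basic equations and conditions of the form
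$$f_k(x_i,x_j)=x_l,\qquad |x_i|,|x_j|<m.$$

A *relation of $A\subseteq\Omega$* is a tuple $(k,u,v,w)$ with $u,v,w\in A$, with $u,v$ bounded, and with $f_k(u,v)=w$. Let $e(A)$ be the number of relations of $A$. For finite $A$, inequality (1) gives $e(A)\le\operatorname{td}A$. Define
$$\delta(A)=\rho(A)-e(A).$$
This function is submodular: $\delta(A\cup B)+\delta(A\cap B)\le\delta(A)+\delta(B)$.

Suppose that $a$ enumerates $A$, and that $J$ is defined at $a$ and has an order-zero entry for each relation of $A$. The values of those entries lie in $A$. So (1) gives
$$\dim A\ \le\ \operatorname{td}J(a)-|\Lambda|\ \le\ \operatorname{td}A-e(A)\ \le\ \delta(A).\tag{2}$$

Now work in $\mathbb R_f$. Its language is countable, so we can choose a countable dense dcl-independent set $H\subseteq\Omega$. By (2), $\delta(A)\ge|A\cap H|$ for every finite $A\subseteq\Omega$. Call $A$ *balanced* if equality holds.

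The function $\delta(A)-|A\cap H|$ is non-negative and submodular. Hence the union of two balanced sets is balanced. If $A$ is balanced, then all inequalities in (2) are equalities, and $A\subseteq\operatorname{dcl}(A\cap H)$.

**Definition.** Let $M$ be the union of all balanced sets. Let $\mathcal M$ be the structure on $M$ with a predicate for $X\cap M^n$ for each $\emptyset$-definable $X\subseteq\mathbb R^n$.

We have $H\subseteq M\subseteq\operatorname{dcl}(H)$, so $M$ is countable.

**Proposition 3.1.** *The following hold in every elementary extension $(R,N)$ of $(\mathbb R_f,M)$.*

**(P0)** *$N$ is dense in $\Omega$, is closed under span, and is closed under each $f_k$ at bounded arguments.*

**(P1)** *On $N$ we have $\rho=\operatorname{td}$. The family of all $\partial^\alpha f_k(u,v)$, with $|\alpha|\ge1$ and $u,v\in N$ bounded, is algebraically independent over $\mathbb Q(N)$.*

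**(P2)** *Let $(b,c)$ have distinct coordinates, those of $b$ in $N$ and those of $c$ outside $N$. Let $J$ be defined at $(b,c)$. Write $J(x,y)=(J_0(x),J_1(x,y))$, where $J_0$ collects the entries involving only $x$. Suppose that polynomials $p=(p_1,\dots,p_r)$ in $\mathbb Q[W_0,W_1]$ vanish at $J(b,c)$, and that $\partial p/\partial W_1$ has rank $r$ there. Then $\partial(p\circ J)/\partial y$ has rank $r$ at $(b,c)$.*

**(P3)** *Let $S\subseteq\Omega^n$ be special and $z\in S$. Every neighbourhood of $z$ contains a point of $S\cap N^n$ that agrees with $z$ in all coordinates $i$ with $z_i\in N$.*

*Proof.* Each assertion is a first-order scheme. This needs comment only for $\rho=\operatorname{td}$ in the group case, where it is equivalent to the $\mathbb Q$-linear independence of distinct elements of $N$. So we may work in $(\mathbb R_f,M)$.

(P0) The set $M$ contains $H$. Adjoining to a balanced set an element of its span, or a value of some $f_k$ on it, does not increase $\delta$. So the set remains balanced.

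(P1) Every finite subset of $M$ lies in a balanced set $A$. Equality in the last step of (2) gives $\rho(A)=\operatorname{td}A$. So $\rho$-independent subsets of $A$ are algebraically independent. Equality in the middle step says that the entries of $J(a)$ indexed by $\Lambda$, other than the relations, are algebraically independent over $\mathbb Q(A)$.

(P2) Enlarge $b$ to enumerate a balanced set, and enlarge $J_0$ to include its relations. This changes neither the hypothesis nor the conclusion. Let $q$ be local equations for $J_0(b)$ over $\mathbb Q$. Then $(q,p)$ has independent differentials at $J(b,c)$. By (G), the sets
$$Z_0=\{q\circ J_0=0\},\qquad Z=\{q\circ J_0=0,\ p\circ J=0\}$$
are cut out regularly in small rational boxes about $b$ and $(b,c)$. They are $\emptyset$-definable manifolds, and $\dim Z=\dim Z_0+|c|-r$.

Equality in (2) gives $\dim Z_0=\dim b$. By Sard's theorem, the critical values of the projection $Z\to Z_0$ form a $\emptyset$-definable set of smaller dimension. So $b$ is a regular value, and the kernel of the tangent map at $(b,c)$ has dimension $|c|-r$. This kernel is the kernel of $\partial(p\circ J)/\partial y$.

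(P3) Let $b$ enumerate a balanced set containing the coordinates of $z$ that lie in $M$. Let $c$ enumerate the other coordinates, without repetition. Consider local basic equations for $c$ over $b$, together with the $e(bc)-e(b)$ relations of $bc$ that are not relations of $b$.

By (P0), each of these relations has an argument in $c$. It therefore involves its own jet variable in $W_1$, and (P2) applies to the whole system. Near $c$, the solutions form a manifold of dimension
$$s=\rho(c/b)-e(bc)+e(b)=\delta(bc)-\delta(b).$$
This manifold is locally a graph over $s$ coordinates. Choose a solution $c'$ near $c$ with those coordinates in $H$. Then $(b,c')$ has distinct coordinates and satisfies all basic equations and relations of $(b,c)$. Hence
$$\delta(bc')\le\delta(bc)=|b\cap H|+s\le|bc'\cap H|.$$
So $bc'$ is balanced. Substituting $c'$ for $c$ in $z$ gives the required point. ∎

From now on, $(R,N)$ is a monster model of the theory of the pair, and $\mathcal N\succ\mathcal M$ is the structure induced on $N$.

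## 4. Quantifier elimination and dimension

Let $b$ be a tuple of distinct elements of $N$. Let $S_b$ be a special set containing $b$, given by local basic equations for $b$ over $\emptyset$ and all relations of $b$. By (G), $S_b$ is a manifold of dimension $\delta(b)$ near $b$.

The key lemma says that special equations account for every constraint on points of $N$.

**Lemma 4.1 (Lifting).** *Let $z$ lie in the common zero set $Z$ of finitely many jet polynomials. There is a tuple $b$ of distinct elements of $N$, including all coordinates of $z$ that lie in $N$, such that:*

1. *For every $x\in S_b$ near $b$, there is $z'\in Z$ with $z'_i=x_j$ whenever $z_i=b_j$.*
2. *$\delta(b)$ is at most the local dimension of $Z$ at $z$.*

*Proof.* For each order-zero term $f_k(x_i,x_j)$ that occurs, add a new variable and an equation setting it equal to that term. Then identify variables that take equal values at our point. These steps replace $Z$ by a graph over it and then by a linear slice. Neither increases local dimension.

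We may thus assume that $z=(b,c)$ is as in (P2), and that the equations of $Z$ are polynomials in one jet map $J=(J_0,J_1)$. By (P0), the value of each order-zero jet entry of $J_0(b)$ is a coordinate of $b$.

Let $q$ be local equations for $J_0(b)$ over $\mathbb Q$. Choose $p$ over $\mathbb Q$ so that $p(J_0(b),W_1)$ are local equations for $J_1(b,c)$ over $\mathbb Q(J_0(b))$. Then $(q,p)$ are local equations for $J(b,c)$ over $\mathbb Q$. Consequently, near $(b,c)$,
$$q(J_0(x))=0\ \text{ and }\ p(J(x,y))=0\quad\Longrightarrow\quad(x,y)\in Z.\tag{3}$$

We claim that $q\circ J_0$ vanishes on $S_b$ near $b$. On $S_b$, each order-zero jet entry of $J_0(x)$ equals a coordinate of $x$. After this substitution, each component of $q\circ J_0$ is a polynomial in the positive-order derivatives, with coefficients in $\mathbb Q[x]$. By (P1), all these coefficients vanish at $b$. Also by (P1), the local basic equations for $b$ are local equations for $b$ over $\mathbb Q$. So the coefficients vanish on $S_b$ near $b$, proving the claim.

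By (P2) and the implicit function theorem in $R$, there is a continuous definable map $y(x)$ near $b$ with $y(b)=c$ and $p(J(x,y(x)))=0$. By (3), $(x,y(x))\in Z$ for all $x\in S_b$ near $b$. This proves both assertions. ∎

**Theorem 4.2.** *The theory of $\mathcal M$ has quantifier elimination and is weakly o-minimal. For $A\subseteq N$, algebraic and definable closure in $\mathcal N$ both equal*
$$\operatorname{cl}(A):=\operatorname{dcl}(A)\cap N.$$
*In particular, exchange holds. For finite $A\subseteq N$,*
$$\dim A=\min\{\delta(B):A\subseteq B\subseteq N,\ B\text{ finite}\}.\tag{4}$$

*Proof.* Let $X\subseteq R^{n+1}$ be $\emptyset$-definable, and let $D\subseteq N^n$ be the projection of $X\cap N^{n+1}$. We must show that $D$ is the trace of a $\emptyset$-definable set.

Consider a special set $S\subseteq\Omega^m$ and a map $\pi(x)=(x_{i_1},\dots,x_{i_{n+1}})$. Let $S^\circ$ be the interior of $S\cap\pi^{-1}(X)$ relative to $S$. Let $Y_{S,\pi}$ be the projection of $\pi(S^\circ)$ to $R^n$. This set is $\emptyset$-definable in $R$.

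By (P3), $Y_{S,\pi}\cap N^n\subseteq D$. By Lemmas 2.1 and 4.1(1), every point of $D$ lies in some $Y_{S,\pi}$. By saturation of $(R,N)$, finitely many of these sets cover $D$. This proves quantifier elimination.

Thus each $A$-definable subset of $N$ is $X\cap N$ for some $X\subseteq\Omega$ that is $A$-definable in $R$. It is a finite union of convex sets, and by density it is finite only if $X$ is finite. This gives weak o-minimality and the description of the closures.

In (4), the inequality $\le$ follows from (2). For the converse, let $a$ be a dcl-basis of $A$. By Lemma 2.2, $A$ lies in a tuple $(a,z)$ near which a system of jet polynomials defines a manifold of dimension $|a|$. Lemma 4.1(2) gives $B\supseteq A$ with $\delta(B)\le|a|$. ∎

In the group and field cases, $M$ is an archimedean ordered group or real closed field. So $\mathcal M$ is non-valuational.

## 5. The geometry

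In this section, a *closed set* is a finite-dimensional cl-closed subset of $N$. A *subspace* is a span-closed subset of $N$ of finite $\rho$-rank.

Any $V\subseteq N$ of finite $\rho$-rank has $e(V)\le\rho(V)$. So $\delta$ extends to such sets, remains submodular, and satisfies $\delta(V)\ge\dim V$. Call $V$ *strong* if $\delta(V)=\dim V$.

**Lemma 5.1.**

1. *Every $X\subseteq N$ of finite $\rho$-rank lies in a strong subspace contained in $\operatorname{cl}(X)$.*
2. *If $V$ is strong and $X\subseteq V$, then $\dim X=\min\{\delta(Y):X\subseteq Y\subseteq V\}$.*
3. *The intersection of a strong set with a strong set, or with a closed set, is strong.*

*Proof.* For part 1, apply (4) to a $\rho$-basis of $X$ and take the span of a minimizer.

If $V$ is strong and $B$ has finite rank, then $\delta(B\cup V)\ge\dim V=\delta(V)$. Submodularity gives $\delta(B\cap V)\le\delta(B)$. Take $B\supseteq X$ as in part 1, so that $\delta(B)=\dim X$. This proves part 2.

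If $X=V\cap V'$ with $V'$ strong, apply the inequality twice to get $\delta(X)\le\delta(B)$. If $X=V\cap E$ with $E$ closed, then $B\subseteq E$, so $B\cap V=X$. This proves part 3. ∎

**Lemma 5.2.** *Let $X_1,X_2$ be closed and independent over $X_0=X_1\cap X_2$. Let $V$ be a strong subspace containing cl-bases of all three. Put $V_i=V\cap X_i$ and $U=\operatorname{span}(V_1\cup V_2)$. Then $U$ is strong, $V_1$ and $V_2$ are $\rho$-independent over $V_0$, and every relation of $U$ lies in $V_1$ or in $V_2$.*

*Proof.* The $V_i$ are strong, so
$$\dim U=\delta(V_1)+\delta(V_2)-\delta(V_0)\ge\delta(U)\ge\dim U.$$
Hence equality holds both in $\rho(U)\le\rho(V_1)+\rho(V_2)-\rho(V_0)$ and in $e(U)\ge e(V_1)+e(V_2)-e(V_0)$. ∎

**Proposition 5.3.**

1. *In all three cases: if $A,B$ are closed, $a\perp_A B$ and $a\perp_B A$, then $a\perp_{A\cap B}AB$.*
2. *In the set and group cases: if $E$ is closed and $a\perp_E b$, then $a\perp_{E\cap\operatorname{cl}(ab)}b$.*
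3. *In the set case: for closed $E_1,\dots,E_n$,*
$$\dim\bigcup_iE_i\le\sum_{\emptyset\ne I\subseteq\{1,\dots,n\}}(-1)^{|I|+1}\dim\bigcap_{i\in I}E_i.$$

Parts 2 and 3 are forms of Hrushovski's CM-triviality and flatness.

*Proof.* 1. Put $D=\operatorname{cl}(AB)$. Take a strong subspace $V$ containing $a$ and cl-bases of $A$, $B$ and $A\cap B$. Apply Lemma 5.2 to $\operatorname{cl}(aA),D$ over $A$, and to $\operatorname{cl}(aB),D$ over $B$. Let $U$ be the intersection of the two resulting spans. It is strong and contains $a$ and $V\cap D$, so $\delta(U)=\dim(aD)$.

Let $w$ consist of $a$ and the elements occurring in the $r=e(U)-e(V\cap D)$ relations of $U$ that do not lie in $V\cap D$. By Lemma 5.2,
$$w\subseteq V\cap\operatorname{cl}(aA)\cap\operatorname{cl}(aB).$$
So $w$ is $\rho$-independent from $V\cap D$ over $V\cap A$, and also over $V\cap B$.

It follows that $w$ is $\rho$-independent from $V\cap D$ over $V_0=V\cap A\cap B$. In the set and group cases, this is modularity of $\rho$. In the field case, consider the locus of $w$ over the algebraically closed field $(V\cap D)(\sqrt{-1})$. Its smallest field of definition lies in both $(V\cap A)(\sqrt{-1})$ and $(V\cap B)(\sqrt{-1})$, hence in $V_0(\sqrt{-1})$.

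Therefore
$$\begin{aligned}\dim(a/A\cap B)&\le\delta(wV_0)-\delta(V_0)\le\rho(w/V_0)-r\\&=\rho(w/V\cap D)-r\le\delta(U)-\delta(V\cap D)=\dim(a/D).\end{aligned}$$

2\. Put $C=\operatorname{cl}(ab)$. Apply Lemma 5.2 to $\operatorname{cl}(aE)$ and $\operatorname{cl}(bE)$, choosing $V$ to contain also $a$, $b$ and a cl-basis of $E\cap C$. The subspaces $W=U\cap C$ and $W_i=V_i\cap C$ are strong. Every relation of $W$ lies in $W_1$ or $W_2$. By modularity of $\rho$,
$$\dim(W_1W_2)=\dim W=\delta(W)\ge\delta(W_1)+\delta(W_2)-\delta(W_0).$$
So $W_1\perp_{W_0}W_2$. Finally, $a\subseteq W_1$, $b\subseteq W_2$ and $\operatorname{cl}(W_0)=E\cap C$.

3\. Take a finite strong $V$ containing cl-bases of all the intersections, and put $V_i=V\cap E_i$. Inclusion–exclusion, applied to points and to relations, gives
$$\delta\Big(\bigcup_iV_i\Big)\le\sum_{I\ne\emptyset}(-1)^{|I|+1}\delta\Big(\bigcap_{i\in I}V_i\Big).$$
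The left side is at least $\dim\bigcup_iE_i$. Each set on the right is strong. ∎

We next handle imaginaries. The deduction from Proposition 5.3(1) follows an idea of Yoneda [Yo]. As usual under exchange, the dimension of a $C$-definable set in $\mathcal N$ is the maximum of $\dim(a/C)$ over its points. It does not depend on $C$.

**Lemma 5.4.** *A definable equivalence relation $E$ on a subset of $N^k$ has only finitely many classes of dimension $k$.*

*Proof.* For $Y\subseteq N^m$ definable in $\mathcal N$, let $O(Y)$ be the interior of its topological closure in $\Omega^m$. Write $Y=X\cap N^m$ with $X\subseteq\Omega^m$ definable in $R$. By o-minimality and density, $O(Y)$ is the interior of the closure of $X$, and the interior of $X$ is dense in it. So $O(Y)$ is definable in $R$, and it is non-empty if $\dim Y=m$. Disjoint sets $Y$ have disjoint sets $O(Y)$.

We claim that
$$\bigcup_{D\text{ a class of }E}O(D)=\{x:(x,x)\in O(E)\}.$$
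The inclusion $\subseteq$ is clear. Conversely, suppose $B\times B\subseteq O(E)$ for an open box $B$. Write $E=\tilde E\cap N^{2k}$ with $\tilde E$ definable in $R$. Then $(B\times B)\setminus\tilde E$ has dimension less than $2k$. So for some $a\in B\cap N^k$ the fibre $\tilde E_a$ is dense in $B$. Then $B\subseteq O(D)$ for the class $D$ of $a$.

The union is thus definable in $R$, and each $O(D)$ is a definable clopen subset of it. The union has only finitely many definably connected components. ∎

**Proposition 5.5.** *Every imaginary of $\mathcal N$ is interalgebraic with a finite tuple from $N$.*

*Proof.* Let $\eta$ be a class $D$ of a $\emptyset$-definable equivalence relation on $N^n$, and put $k=\dim D$. Take $a'\in D$. By Neumann's lemma there is $a''\equiv_\eta a'$ with
$$\operatorname{acl}^{\rm eq}(a')\cap\operatorname{acl}^{\rm eq}(a'')=\operatorname{acl}^{\rm eq}(\eta).$$
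Choose $a\in D$ with $\dim(a/a'a'')=k$. Since $D$ is definable over each of $a'$ and $a''$, we have $\dim(a/a')=\dim(a/a'')=k$.

Let $c$ be a cl-basis of $\operatorname{cl}(a')\cap\operatorname{cl}(a'')$. Then $c\in\operatorname{acl}^{\rm eq}(\eta)$, and Proposition 5.3(1) gives $\dim(a/c)=k$. So $a$ lies in a $c$-definable set $Y$ on which a coordinate projection to $N^k$ is injective. The set $D\cap Y$ has dimension $k$. By Lemma 5.4, only finitely many classes meet $Y$ in dimension $k$. Hence $\eta\in\operatorname{acl}^{\rm eq}(c)$. ∎

We extend cl, dim and $\perp$ to imaginaries by replacing each imaginary with an interalgebraic real tuple.

## 6. Proofs of Theorems A and B

**Proposition 6.1.** *In all three cases the theory is non-trivial and non-linear.*

*Proof.* Take distinct $x,s,t\in H$. Put $w=f_0(x,s)$, $y=f_0(w,t)$ and $a=(x,y)$. Let $a'=(x',y')$ be any realization of $\operatorname{tp}(a/st)$ independent from $a$ over $st$. Put $w'=f_0(x',s)$, so that $y'=f_0(w',t)$.

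The set $\{s,t,x,x',w,w'\}$ has dimension 4 and at least two relations. By (2), its $\rho$-rank is 6. So
$$C=\{s,t,x,x',w,w',y,y'\}$$
has at least four distinct relations. It has dimension 4, and (2) forces $\rho(C)=8$ and $e(C)=4$. Thus $C$ is strong.

By Lemma 5.1(2), the dependent elements $x,s,w$ are pairwise independent: their three-element set is strong and has just one relation. So the theory is non-trivial.

On the vertices $s,w,t,w'$, the four relations of $C$ form a 4-cycle. Every set of vertices of a cycle spans at most as many edges as it has vertices. Hence $\delta(Y)\ge4$ whenever $\{x,y,x',y'\}\subseteq Y\subseteq C$. By Lemma 5.1(2), $\dim(aa')=4$. So $\dim(a/a')=2$, whereas $\dim(a/a'st)=1$. Thus $a\perp_{a'}st$ fails for every such $a'$. ∎

In the next two proofs, a group or field is type-definable over a small model $C$. All generic elements and conjugates are chosen over $C$. Only finitely many elements occur in each proof. So there is a finite $c\subseteq C$ over which the operations are defined and all tuples of these elements have the same dimension as over $C$. We apply Proposition 5.3 with $c$ adjoined to every set, and suppress $c$ from the notation.

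**Proposition 6.2.** *In the set case, no infinite group is type-definable in $\mathcal N^{\rm eq}$.*

*Proof* (following [Hr]). Suppose $G$ is such a group. Let $d$ be the largest dimension of an element of $G$ over $C$. By Proposition 5.5 and saturation, $0<d<\infty$.

Choose independent $a_1,a_2,a_3\in G$ of dimension $d$, and put $a_4=1$. Define
$$b_{ij}=a_i^{-1}a_j,\qquad E_i=\operatorname{cl}(b_{jk}:j,k\ne i).$$
The three $b_{ij}$ along any spanning tree of $\{1,2,3,4\}$ determine $a_1,a_2,a_3$. So they are independent and each has dimension $d$. It follows that each $E_i$ has dimension $2d$, and any two $E_i$ together have dimension $3d$.

By submodularity, $E_i\cap E_j=\operatorname{cl}(b_{kl})$ whenever $\{i,j,k,l\}=\{1,2,3,4\}$. Triple intersections therefore have dimension 0. Proposition 5.3(3) now gives $3d\le8d-6d$, a contradiction. ∎

**Proposition 6.3.** *In the group case, no infinite field is type-definable in $\mathcal N^{\rm eq}$.*

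*Proof.* We use the point–line–plane configuration, as in [Pi]. Suppose there is such a field, and let $d>0$ be the largest dimension of one of its elements. Choose independent elements $\alpha,\beta,\gamma,\lambda,\mu,x$ of dimension $d$. Using the field's operations, put $y=\lambda x+\mu$ and
$$P=(\alpha,\beta,\gamma),\qquad \ell=(\lambda,\mu,\alpha+\beta\lambda,\gamma+\beta\mu),\qquad p=(x,y,\alpha x+\beta y+\gamma).$$
Each of the tuples $(\ell,\beta,x)$ and $(p,\alpha,\beta,\lambda)$ determines all six original elements. So $\dim\ell=4d$ and $\dim p=3d$.

Since $p$ is determined by $\ell$ and $x$, we have $p\perp_\ell P$. By Proposition 5.3(2),
$$p\perp_E P,\qquad\text{where }E=\operatorname{cl}(\ell)\cap\operatorname{cl}(pP).$$
We show that $E=\operatorname{cl}(\emptyset)$. Since $N$ is ordered, automorphisms fixing $\ell$ fix $E$ pointwise.

Take $p'\equiv_{\ell P}p$, independent from $p$ over $\ell P$, with first coordinates $x',y'$. Then $x'\ne x$. So $(P,x,y,x',y')$ determines $\lambda,\mu$ and has dimension $7d$. Hence $p\perp_Pp'$, and
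$$E\subseteq\operatorname{cl}(pP)\cap\operatorname{cl}(p'P)=\operatorname{cl}(P).$$

Next take $P'=(\alpha',\beta',\gamma')\equiv_\ell P$, independent from $P$ over $\ell$. Then $\beta'\ne\beta$ and $\dim(\ell PP')=6d$. The equations
$$\alpha+\beta\lambda=\alpha'+\beta'\lambda,\qquad\gamma+\beta\mu=\gamma'+\beta'\mu$$
determine $\ell$ from $PP'$. Hence $P\perp P'$, and $E\subseteq\operatorname{cl}(P)\cap\operatorname{cl}(P')=\operatorname{cl}(\emptyset)$.

Thus $p\perp P$. But $\dim(p/P)\le2d<\dim p$, a contradiction. ∎

Theorem 4.2 and Propositions 6.1 and 6.3 prove **Theorem B**.

It remains to identify the pregeometry in the set case. For a finite structure $A$ with one ternary relation, let $\delta(A)$ be $|A|$ minus the number of related triples. A finite subset of a ternary structure is *strong* if no finite superset has smaller $\delta$.

*Hrushovski's ab initio structure* $\mathcal U$ is the countable ternary structure characterized by two properties:

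- $\delta\ge0$ on its finite subsets;
- if a finite $A$ is strong both in $\mathcal U$ and in a finite structure $B$, then $B$ embeds over $A$ onto a strong subset of $\mathcal U$.

Its pregeometry has rank function $\dim X=\min\{\delta(Y):X\subseteq Y\subseteq\mathcal U,\ Y\text{ finite}\}$. Lemma 5.1(2) holds in $\mathcal U$ with the same proof.

**Proposition 6.4.** *In the set case, the pregeometries of $\mathcal M$ and $\mathcal U$ are isomorphic.*

*Proof.* View both structures as hypergraphs with repeated edges allowed. Each relation or related triple contributes one edge, its underlying set of one, two or three points.

We show that rank-preserving bijections between finite strong subsets form a back-and-forth system. The empty map is one such bijection. On each side, every finite set lies in a finite strong set.

Identify the domain and range of a given bijection with a set $A$. Let $B\supseteq A$ be finite and strong on one side. Call its vertices outside $A$, and its edges not contained in $A$, *new*. Applying Lemma 5.1(2) to $B$ and to $A$ gives, for $X\subseteq B$,
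$$\dim X=\min_{X\subseteq Y\subseteq B}\big(\dim(Y\cap A)+|Y\setminus A|-\#\{\text{new edges in }Y\}\big).$$
Indeed, $\ge$ follows from $\delta(Y\cap A)\ge\dim(Y\cap A)$. For $\le$, enlarge $Y\cap A$ inside $A$ to a set whose $\delta$ equals $\dim(Y\cap A)$. (Compare the changing lemmas of [EF].)

So it suffices to find a strong extension of $A$ on the other side with the same pattern of new vertices and edges. Note that $A$ is strong in $B$ exactly when any $j$ new edges cover at least $j$ new vertices. This condition depends only on the pattern.

*From $\mathcal M$ to $\mathcal U$.* A set of size $j\le3$ occurs at most $j$ times as an edge, and it is the underlying set of at least $j$ ordered triples. So the new edges can be represented by distinct triples. Now apply the extension property of $\mathcal U$.

*From $\mathcal U$ to $\mathcal M$.* By Hall's marriage theorem, choose distinct new vertices $v_\epsilon\in\epsilon$, one for each new edge $\epsilon$. Write $\epsilon=\{u_\epsilon,u'_\epsilon,v_\epsilon\}$, allowing repetitions. Let $s$ be the number of unmatched new vertices.

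Take a balanced $A^+\supseteq A$. For the new vertices $v$, choose disjoint non-degenerate compact intervals $I_v\subseteq(0,\infty)\setminus A^+$. Place each unmatched $v$ at a point of $H\cap I_v$.

Let $Q$ be a compact interval containing $A$ and all the $I_v$. Since $(g_k)$ is dense in $\mathcal E$, there are indices $k_\epsilon$ with $f_{k_\epsilon}(Q^2)\subseteq I_{v_\epsilon}$. By Brouwer's fixed point theorem, the matched vertices can be placed in their intervals so that
$$v_\epsilon=f_{k_\epsilon}(u_\epsilon,u'_\epsilon)\quad\text{for all }\epsilon.$$

Call the resulting set $B'\supseteq A$. We have $\delta(A^+\cup B')\le\delta(A^+)+s$, and we have added $s$ points of $H$. So $A^+\cup B'$ is balanced, and $B'\subseteq M$. These $s$ points are independent over $A\subseteq\operatorname{dcl}(A^+\cap H)$. Hence
$$\delta(A)+s=\dim A+s\le\dim B'\le\delta(B')\le\delta(A)+s.$$
So $B'$ is strong and has exactly the prescribed new edges. ∎

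Theorem 4.2 and Propositions 6.1, 6.2 and 6.4 prove **Theorem A**.

## 7. Proof of Theorem C

We work in the field case. By (P1), the $\emptyset$-definable real number $\partial_1f_0(0,0)$ is not in $M$. It determines a definable cut with no endpoint in $M$. So $\mathcal M$ is not o-minimal.

For a finite tuple $a$ in $N$, put
$$L(a)=\operatorname{dcl}(a)\preceq R,\qquad K(a)=L(a)\cap N=\operatorname{cl}(a).$$
We will show that $K(a)$ is dense in $L(a)$. The idea is that difference quotients take values in $N$, although derivatives do not.

**Lemma 7.1.** *For every $\gamma\in L(a)$ there are $\varepsilon>0$ in $L(a)$ and an increasing homeomorphism $\sigma$ from $(-\varepsilon,\varepsilon)$ onto an open interval, $a$-definable in $R$, such that $\sigma(0)=\gamma$ and*
$$t\in N\iff\sigma(t)\in N\qquad(0<|t|<\varepsilon).$$

*Proof.* By Lemma 2.2, $\gamma$ is the first coordinate of a non-singular solution $z^0$ of a square system $F(a,z)=0$. Being isolated, $z^0$ lies in $L(a)$.

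Replace each term $\partial^\alpha f_k(u)$ of $F$, where $u$ is a pair of variables, by
$$t^{-2|\alpha|}\sum_{\beta\le\alpha}(-1)^{|\alpha-\beta|}\binom\alpha\beta f_k(u+t^2\beta).$$
Over $\mathbb R$, this extends analytically to $t=0$, with value $\partial^\alpha f_k(u)$. We obtain a smooth $\emptyset$-definable system $F^*(x,z,t)$ near $(a,z^0,0)$. It is even in $t$, and $F^*(x,z,0)=F(x,z)$.

The implicit function theorem gives an $a$-definable smooth even curve $z(t)$ of non-singular solutions of $F^*(a,z,t)=0$, with $z(0)=z^0$. Put
$$\sigma(t)=z_1(t)+t.$$
Then $\sigma(0)=\gamma$ and $\sigma'(0)=1$. Choose $0<\varepsilon<1$ in $L(a)$ so that the curve is defined and $\sigma'>0$ on $(-\varepsilon,\varepsilon)$.

Consider the equations $F^*(x,z,t)=0$ and $v=z_1+t$. Clear the powers of $t$ from denominators. Introduce variables for the points $u+t^2\beta$ and for the values of the $f_k$ there. With suitable bounds on the arguments, the result defines a special set $S$.

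Fix $0<|t_0|<\varepsilon$. Near the point corresponding to $t_0$, the fibre of $S$ over $x=a$ is our curve. Both $t$ and $v$ are injective on that curve. So the point is isolated in the fibre over $(x,t)=(a,t_0)$, and also in the fibre over $(x,v)=(a,\sigma(t_0))$. By (P3), if either $t_0$ or $\sigma(t_0)$ lies in $N$, then all coordinates of the point do. ∎

**Lemma 7.2.** *$K(a)$ is dense in $L(a)$.*

*Proof.* We first show that $K(a)$ is cofinal in $L(a)$, by induction on the length of $a$. For the empty tuple, $\mathbb Q\subseteq K(\emptyset)\subseteq L(\emptyset)\subseteq\mathbb R$.

Let $a=(a',v)$. If $L(a')$ is cofinal in $L(a)$, the induction hypothesis suffices. Otherwise, choose $\omega\in L(a)$ with $\omega>L(a')$. Then $v\notin L(a')$. By exchange, $v=h(\omega)$ for some function $h$ that is $a'$-definable in $R$. Let $\gamma\in L(a')\cup\{\pm\infty\}$ be the limit of $h$ at $+\infty$.

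If $\gamma=\pm\infty$, put $t=1/|v|$. Otherwise $v-\gamma$ is non-zero and infinitesimal over $L(a')$. In that case put $t=|\sigma^{-1}(v)|$, where $\sigma$ is given by Lemma 7.1 for $a'$ and $\gamma$.

In both cases $t\in K(a)$ is a positive infinitesimal over $L(a')$, and $L(a)=L(a',t)$. By polynomial boundedness, every element of $L(a)$ is below some $t^{-n}$. This proves cofinality. Since $K(a)$ is a field, its positive elements are also coinitial in $L(a)_{>0}$.

Now let $\gamma_1<\gamma_2$ lie in $L(a)$. Apply Lemma 7.1 to their midpoint. For sufficiently small positive $t\in K(a)$, we have $\sigma(t)\in K(a)\cap(\gamma_1,\gamma_2)$. ∎

**Skolem functions.** Let $D\subseteq N$ be non-empty and $a$-definable. Write $D=X\cap N$, where $X$ is $a$-definable in $R$. If $X$ is finite, then $D\subseteq K(a)$. Otherwise $X$ contains an interval with endpoints in $L(a)$, so $D$ meets $K(a)$ by Lemma 7.2. Thus every non-empty $a$-definable subset of $N$ has an $a$-definable point. By compactness, the theory has definable Skolem functions.

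**Imaginaries.** Let $\eta$ be an imaginary. By Proposition 5.5 it is interalgebraic with a real tuple $c$. Since $N$ is ordered, $c\in\operatorname{dcl}^{\rm eq}(\eta)$. Since there are Skolem functions, $K(c)$ is an elementary substructure of $\mathcal N$. Hence
$$\eta\in\operatorname{acl}^{\rm eq}(c)=\operatorname{dcl}^{\rm eq}(c).$$
So the theory eliminates imaginaries, and it does so uniformly because $0$ and $1$ are definable. Applying a Skolem function to the code of a definable set gives definable choice. This proves **Theorem C**. ∎
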